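\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\renewcommand{\Re}{\mathrm{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Pure cubic and Kummer twists]{On the nonvanishing of pure cubic and Kummer twists of $L$-functions for $\PGL_2$}
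\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We integrate a cusp form on a quaternion algebra against an Eisenstein series on an odd degree cover of $\PGL_2$ over a quadratic extension, and obtain a sum of toric periods. As an application, let $\pi$ be any cuspidal representation of $\PGL_2$ over $\Q$, and let $\rho_d$ be the two-dimensional Artin representation attached to $x^3-d$. We show that if $L(\frac12,\pi\times\rho_d)$ is nonzero for one $d$, then it is nonzero for $\gg X^{1/6-\epsilon}$ cube-free integers $1\le d\le X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, $\A$ its adele ring, and $n\ge 3$ an odd integer. Throughout, we suppose that $K=F(\mu_n)$ has degree two over $F$ and that its nontrivial $F$-automorphism $x\mapsto \bar x$ inverts $\mu_n$. For $n=3$ this only says that $\sqrt{-3}\notin F$. For general $n$, one can take any totally real field containing $\cos(2\pi/n)$. Each $d\in F^\times$ defines a Kummer character $\chi_d$ of $K^\times\A^\times\bs\A_K^\times$, which cuts out $K(\sqrt[n]{d})$. This paper is about the central values
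$$L(\tfrac12,\pi_K\otimes\chi_d),\qquad d\in F^\times/F^{\times n},$$
where $\pi$ is a cuspidal automorphic representation of $\PGL_2(\A)$ and $\pi_K$ is its base change to $K$. We prove that either all of them vanish, or infinitely many do not.

Our tool is the following integral. Let $B$ be a quaternion algebra over $F$ containing $K$, and let $H=B^\times/F^\times$. Then $H(\A)$ is a subgroup of $\PGL_2(\A_K)$. The latter group has an $n$-fold metaplectic cover, which splits over $H(\A)$. So for an Eisenstein series $E(g,f,z)$ on the cover and a cusp form $\varphi$ on $H(\A)$, we can form
$$I(\varphi,f,z)=\int_{H(F)\bs H(\A)}\varphi(h)E(h,f,z)\,dh.$$
This integral unfolds to a sum, over $d$, of the toric periods of $\varphi$ against $\chi_d$.

Write $(d)=\fd(d)\mathfrak a^n$, where $\fd(d)$ is an integral ideal free of $n$-th powers, and let $|\fd(d)|$ be its norm.

\begin{thm}\label{thm: main}
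Suppose that $L(\frac12,\pi_K\otimes\chi_{d_0})\ne0$ for some $d_0\in F^\times$. Let $S_0$ be a finite set of places of $F$ and let $\epsilon>0$. Then for every prime $\fq$ of $F$ which is inert in $K$ and has sufficiently large norm $q$, there is $d\in F^\times$ such that
\begin{enumerate}
\item $L(\frac12,\pi_K\otimes\chi_d)\ne 0$;
\item $d\in d_0F_v^{\times n}$ for all $v\in S_0$;
\item $\fq$ divides $\fd(d)$, and $|\fd(d)|\le q^{2n+\epsilon}$.
\end{enumerate}
In particular, as $X\to\infty$, conditions $(1)$ and $(2)$ hold for $\gg X^{1/(2n)-\epsilon}$ classes $d\in F^\times/F^{\times n}$ with $|\fd(d)|\le X$.
\end{thm}

Now take $F=\Q$ and $n=3$, and let $\rho_d$ be the Artin representation induced from $\chi_d$. If $d$ is not a cube, then $\zeta(s)L(s,\rho_d)$ is the zeta function of $\Q(\sqrt[3]{d})$. For $d=1$ we have $L(s,\pi\times\rho_1)=L(s,\pi)L(s,\pi\otimes(\frac{-3}{\cdot}))$.

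\begin{cor}\label{cor: cubic}
Let $d_0$ be a positive integer and let $\epsilon>0$.
\begin{enumerate}
\item Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_\Q)$ with $L(\frac12,\pi\times\rho_{d_0})\ne0$. Then $L(\frac12,\pi\times\rho_d)\neq0$ for $\gg X^{1/6-\epsilon}$ cube-free integers $1\le d\le X$.
\item Let $\mathcal E/\Q$ be an elliptic curve without complex multiplication by an order of $\Q(\sqrt{-3})$, with $L(\mathcal E,\rho_{d_0},1)\ne0$. Then $\mathcal E(\Q(\sqrt[3]{d}))$ and $\mathcal E(\Q)$ have the same rank for $\gg X^{1/6-\epsilon}$ cube-free integers $1\le d\le X$.
\end{enumerate}
\end{cor}

Both statements are proved in \S\ref{sec: proof}. Some hypothesis is necessary, since Dokchitser \cite{Do} found an elliptic curve whose analytic rank grows in every pure cubic field. One expects a suitable $d_0$ to exist as soon as the root numbers allow it. We do not prove this, and the exponent $1/(2n)$ should be far from the truth.

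Several nonvanishing theorems for twists of fixed order are known. Quadratic twists were treated by Friedberg and Hoffstein \cite{FH}. The closest result to ours is due to Brubaker, Bucur, Chinta, Frechette and Hoffstein \cite{BBCFH}: over a field containing $\mu_n$, one nonvanishing twist of order $n$ gives infinitely many. For cubic twists over $\Q(\sqrt{-3})$, Brubaker, Friedberg and Hoffstein \cite{BFH} need no initial twist. Applied to $\pi_K$, these theorems produce elements $d\in K^\times$, and they say nothing about the much thinner set $F^\times$. Congruence methods \cite{FKK,KN} give strong lower bounds for Dirichlet twists of holomorphic forms, and a version for ring class twists of elliptic curves is announced in \cite{KN}. They rest on the algebraicity of the $L$-values and on hypotheses modulo a prime dividing the order. For particular elliptic curves, Iwasawa theory also controls ranks over pure cubic fields; see \cite{DD}. Theorem \ref{thm: main} needs no algebraicity and no condition on a Galois representation. To my knowledge, even the infinitude in Corollary \ref{cor: cubic}(1) was not known for a general Maass form.

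Our sum of toric periods can be seen as a nonsplit counterpart of the Dirichlet series of twisted $L$-values in \cite{BBCFH}. The unfolding along two orbits is the one familiar from Jacquet and Lai \cite{JL}, and the local computation of intertwining operators follows Kazhdan and Patterson \cite{KP}. We use the functional equation in the form of a Poisson summation formula, as in \cite{BK}. The proof then evaluates one piece of the integral in two ways, by this formula and by Hecke operators at $\fq$. The two answers disagree unless some period ramified at $\fq$ is nonzero.

\section{The groups and their covers}

\subsection{Hilbert symbols}
Places of $F$ are denoted by $v$ and places of $K$ by $w$. Put $K_v=K\otimes F_v$ and $\Nm x=x\bar x$. We fix an embedding $\mu_n\subset\C^\times$. For $x,y\in K_v^\times$, let $(x,y)_v$ be the product of the $n$-th order Hilbert symbols at the places $w\mid v$. For ideles, put $(x,y)=\prod_v(x_v,y_v)_v$.

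The symbols are Galois equivariant, so $(\bar x,\bar y)_v=(x,y)_v^{-1}$. As $n$ is odd, it follows that
\begin{equation}\label{eq: symbol}
(F_v^\times,F_v^\times)_v=1,\qquad (t/\bar t,x)_v=(t,\Nm x)_v\quad (t,x\in K_v^\times).
\end{equation}
Put $m=(n+1)/2$. We will use the identity
\begin{equation}\label{eq: decomposition}
x=(x/\bar x)^m(\Nm x)^m x^{-n}.
\end{equation}
Let $T$ be the torus over $F$ with $T(F)=K^\times/F^\times$, and give $[T]=T(F)\bs T(\A)$ volume one. For $d\in F^\times$, put $\chi_d(t)=(t,d)$. By reciprocity and \eqref{eq: symbol}, this is a character of $[T]$.

\begin{lem}\label{lem: kummer}
The map $d\mapsto\chi_d$ identifies $F^\times/F^{\times n}$ with the group of characters of $[T]$ of order dividing $n$.
\end{lem}
\begin{proof}
By Kummer theory and class field theory, such a character $\chi$ equals $(\cdot,x)$ for a unique $x\in K^\times/K^{\times n}$. From $\chi(\bar t)=\chi(t)^{-1}$ we get $x/\bar x\in K^{\times n}$, and so $x\in F^\times K^{\times n}$ by \eqref{eq: decomposition}. Taking norms shows that $F^\times\cap K^{\times n}=F^{\times n}$.
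\end{proof}

\subsection{Subgroups}
Let $G=\mathrm{Res}_{K/F}\PGL_2$, and write
$$u(y)=\begin{pmatrix}1&y\\&1\end{pmatrix},\quad u^-(y)=\begin{pmatrix}1&\\y&1\end{pmatrix},\quad a(x)=\begin{pmatrix}x&\\&1\end{pmatrix},\quad w_0=\begin{pmatrix}&-1\\1&\end{pmatrix}.$$
Let $U,U^-,D$ be the subgroups formed by the first three kinds of matrices, and let $P=DU$. The bottom row identifies $P\bs G$ with the projective line over $K$. Let $\CK=\prod_w\CK_w$ be the standard maximal compact subgroup of $G(\A)$, and put $\CK_v=\prod_{w\mid v}\CK_w$. Define $\eta=\prod_v\eta_v=\prod_w\eta_w$ by
$$\eta(u(y)a(x)\kappa)=|x|_{\A_K}^{1/2},\qquad \kappa\in\CK.$$
Thus $\eta_w(g)$ is $|\det g|_w^{1/2}$ divided by the norm $\|\cdot\|_w$ of the bottom row of $g$. At a complex place, this norm is the square of the Euclidean length.

Write $K=F(\sqrt\Delta)$. Let $B=K\oplus Kj$ be a quaternion algebra over $F$, with $jx=\bar xj$ and $j^2=\delta\in F^\times$. The map
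$$x+yj\mapsto\begin{pmatrix}x&y\\ \delta\bar y&\bar x\end{pmatrix}$$
embeds the algebraic group $H=B^\times/F^\times$ in $G$. We have $H\cap P=T$, where $t\in T$ is identified with $a(t/\bar t)$. In particular, each $\eta_v$ is left $T(F_v)$-invariant. We call the line spanned by $(\delta\bar y,\bar x)$ \emph{isotropic} if $\Nm x-\delta\Nm y=0$. The other lines form the open orbit $P\bs PH\cong T\bs H$.

A finite place $v$ is \emph{good} if $2n$, $\Delta$ and $\delta$ are units at $v$. Then $v$ is unramified in $K$, and the order $\CO_{K_v}\oplus\CO_{K_v}j$ is isomorphic to $M_2(\CO_v)$. Let $H(\CO_v)\subset\CK_v$ be the image of its unit group, and give it volume one. Let $q_v$ be the size of the residue field and $\varpi$ a uniformizer.

\begin{lem}\label{lem: height}
The function $\eta$ is bounded on $H(\A)$. Let $v$ be good and $h\in H(F_v)$.
\begin{enumerate}
\item We have $\eta_v(h)=q_v^{-k_v(h)}$ for an integer $k_v(h)\ge0$, and $k_v(h)=0$ if and only if $h\in T(F_v)H(\CO_v)$.
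\item If $v$ is inert, then $T(F_v)\subset H(\CO_v)$, and the set $C_k=\{h:k_v(h)=k\}$ is the $H(\CO_v)$-double coset of $\diag(\varpi^k,1)$ in $H(F_v)\cong\PGL_2(F_v)$. The group $T(F_v)$ acts transitively on $C_k/H(\CO_v)$.
\end{enumerate}
\end{lem}
\begin{proof}
At any place, if $h$ is represented by $x+yj$, then
$$\eta_v(h)=|\Nm x-\delta\Nm y|_v\Big/\prod_{w\mid v}\|(\delta\bar y,\bar x)\|_w.$$
Left multiplication by $K_v^\times$ lets us assume that the row has norm one at each $w\mid v$. So $\eta_v$ is bounded on $H(F_v)$. If $v$ is good, then $x+yj$ is now integral and $k_v(h)$ is the valuation of its reduced norm. This gives (1) and the first assertion.

If $v$ is inert, then $K_v^\times=F_v^\times\CO_{K_v}^\times$, and the row has norm one exactly when $x+yj$ is a primitive element of $M_2(\CO_v)$. This identifies $C_k$. View the order as $\mathrm{End}_{\CO_v}(\CO_{K_v})$. Then $C_k/H(\CO_v)$ is the set of lattices $\CO_ve+\varpi^k\CO_{K_v}$ with $e\in\CO_{K_v}^\times$, and $\CO_{K_v}^\times$ permutes these transitively.
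\end{proof}

\subsection{The metaplectic cover}
Fix an integer $c$ with $4c\equiv1\pmod n$. By Matsumoto \cite{Ma}, the symbol $(\ ,\ )^c$ defines topological central extensions of $\SL_3(K_v)$ and $\SL_3(\A_K)$ by $\mu_n$. They split over $\SL_3(K)$, over $\SL_3(K_v)$ for archimedean $v$, and over $\SL_3(\CO_{K_v})$ for finite $v\nmid n$. The restriction to $\SL_3(F_v)$ is the extension defined by the restricted symbol, so it splits by \eqref{eq: symbol}.

All these subgroups are perfect, and so are $\SL_3(\CO_v)$ and $\SL_3(F)$. A perfect group has at most one splitting. Hence the splittings over $\SL_3(F_v)$ and $\SL_3(\CO_{K_v})$ agree on $\SL_3(\CO_v)$. We obtain a splitting over $\SL_3(\A)$, and it agrees on $\SL_3(F)$ with the splitting over $\SL_3(K)$.

The elements $\sqrt\Delta,j,\sqrt\Delta j$ form an $F$-basis of the trace zero part of $B$, and a $K$-basis of $\mathfrak{sl}_2(K)$. In this basis, the adjoint representation maps $G(\A)$ to $\SL_3(\A_K)$ and $H(\A)$ to $\SL_3(\A)$. For good $v$, it maps $\CK_v$ to $\SL_3(\CO_{K_v})$. Let $\wt G$ be the cover of $G(\A)$ obtained by pullback; preimages in $\wt G$ will be marked with a tilde. Through the above splittings, we regard
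$$G(F),\qquad H(\A),\qquad \CK_v\quad(v\text{ good})$$
as subgroups of $\wt G$. The lifts agree on $H(F)$ and on $H(\CO_v)$. The groups $U(\A)$ and $U^-(\A)$ also lift. An $n$-divisible group has at most one lift, so these last lifts are compatible with the previous ones and with conjugation.

The image of $a(x)$ in $\SL_3$ is conjugate to $\diag(x,1,x^{-1})$. So the cover has a section $s$ over $D(\A)\cong\A_K^\times$ with $s(x)s(y)=(x,y)^cs(xy)$. If $\tilde x,\tilde y$ are any lifts of $a(x),a(y)$, it follows that
\begin{equation}\label{eq: commutator}
\tilde x\tilde y=(x,y)^m\,\tilde y\tilde x,\qquad \tilde x^n=s(x^n).
\end{equation}
Therefore $Z=\{\tilde x^n:x\in\A_K^\times\}$ is a central subgroup of $\wt D(\A)$ which maps isomorphically onto $\A_K^{\times n}$. It is normalized by $w_0$.

\subsection{An Eisenstein series on $\wt G$}
A function $f$ on $\wt G$ is genuine if $f(\zeta g)=\zeta f(g)$ for $\zeta\in\mu_n$. Let $\CV^\infty$ be the space of smooth genuine functions which are left invariant under $U(\A)$, $D(F)$ and $Z$. Let $\CV$ be its subspace of right $\wt\CK$-finite functions. The group $K^\times\A_K^{\times n}\bs\A_K^\times$ is profinite. So all these functions are bounded, and the $\wt\CK$-isotypic subspaces of $\CV$ are finite dimensional. For $f\in\CV^\infty$, the series
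$$E(g,f,z)=\sum_{\gamma\in P(F)\bs G(F)}f(\gamma g)\eta(\gamma g)^{1+z}$$
converges absolutely for $\Re(z)>1$. Its constant term along $U$ is $f\eta^{1+z}+(M(z)f)\eta^{1-z}$. Here $M(z)f\in\CV^\infty$ is given by
\begin{equation}\label{eq: intertwining}
(M(z)f)(\tilde x\kappa)=\int_{U(\A)}f(\tilde x'w_0u\kappa)\,\eta(w_0u)^{1+z}\,du,\qquad \tilde x'=w_0\tilde xw_0^{-1},
\end{equation}
for $\tilde x\in\wt D(\A)$ and $\kappa\in\wt\CK$, and $U(F)\bs U(\A)$ has volume one. The operator $M(z)$ preserves each isotypic subspace of $\CV$. By \cite[IV.1.8, IV.1.10]{MW}, which covers finite central extensions, it has a meromorphic continuation on $\CV$ and satisfies
\begin{equation}\label{eq: functional equation}
M(-z)M(z)=1.
\end{equation}

\section{A global integral}

Suppose that $\pi$ has a Jacquet--Langlands transfer $\pi^B$ to $H(\A)$. For $\varphi\in\pi^B$ and $d\in F^\times$, put
$$P_d(h)=\int_{[T]}\varphi(th)\chi_d(t)\,dt,\qquad h\in H(\A).$$
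We use Waldspurger's theorem \cite{Wa}, together with the local results of Tunnell \cite{Tu} and Saito \cite{Sa}, in the following form.

\begin{thm}[Waldspurger]\label{thm: waldspurger}
We have $L(\frac12,\pi_K\otimes\chi_d)\ne0$ if and only if there are a quaternion algebra $B\supset K$ to which $\pi$ transfers and a form $\varphi\in\pi^B$ with $P_d(1)\ne0$.
\end{thm}

For $f\in\CV^\infty$, we also define
$$f^d(g)=\int_{[T]}f(tg)\chi_d(t)^{-1}dt.$$

\begin{thm}\label{thm: unfolding}
For $\sigma>1$, the integral $\int_{T(F)\bs H(\A)}|\varphi(h)|\eta(h)^{1+\sigma}dh$ is finite. For $f\in\CV^\infty$ and $\Re(z)>1$, we have
$$I(\varphi,f,z)=\int_{T(F)\bs H(\A)}\varphi(h)f(h)\eta(h)^{1+z}\,dh.$$
Moreover, for each $h\in H(\A)$ there is a finite expansion
\begin{equation}\label{eq: toric expansion}
\int_{[T]}\varphi(th)f(th)\,dt=\sum_{d\in F^\times/F^{\times n}}f^d(h)P_d(h).
\end{equation}
\end{thm}
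\begin{proof}
The series $\sum_\gamma\eta(\gamma h)^{1+\sigma}$ has moderate growth, and $\varphi$ decreases rapidly. Keeping only the terms with $\gamma\in P(F)H(F)$ gives the first assertion. The same majorant allows us to unfold $I(\varphi,f,z)$ along the orbits of $H(F)$ on $\PP^1(K)$. The open orbit gives the stated integral.

If $B$ is a division algebra, there is no other orbit. If $B$ is split, then it is conjugate to $M_2(F)$ inside $M_2(K)$. There is then exactly one more orbit, corresponding to $\PP^1(F)$. Let $\gamma$ represent it. Its stabilizer is a Borel subgroup of $H$, whose unipotent radical $U_H$ satisfies $\gamma U_H\gamma^{-1}\subset U$. So $h\mapsto(f\eta^{1+z})(\gamma h)$ is left $U_H(\A)$-invariant. The contribution of this orbit thus factors through the constant term of $\varphi$, and it vanishes.

Finally, $T(\A)^n\subset Z$. So $t\mapsto f(th)$ is a smooth function on $[T]$ which is invariant under $n$-th powers, and it factors through a finite quotient. By Lemma \ref{lem: kummer}, its Fourier expansion is $f(th)=\sum_d f^d(h)\chi_d(t)$. This gives \eqref{eq: toric expansion}.
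\end{proof}

\section{Unramified calculation}

In this section, $S$ is a finite set of places of $F$ outside of which every place is good. We fix $f\in\CV^\infty$ which is right $\CK_v$-invariant for all $v\notin S$.

\subsection{The restriction of $f$ to $H$}

\begin{lem}\label{lem: support}
Let $h\in H(\A)$. If $f^d(h)\ne0$, then $k_v(h)\equiv v(d)\pmod n$ for all $v\notin S$, and $|\fd(d)|\le C/\eta(h)$. The constant $C$ depends only on $B$ and $S$.
\end{lem}
\begin{proof}
Let $v\notin S$, $t\in\CO_{K_v}^\times$ and $g\in T(\A)h$. Write the $v$-component of $g$ as $u\tilde x\kappa$ with $\kappa\in\CK_v$. Then $v(\Nm x)=2k_v(h)$. The image of $t$ in $T(F_v)$ lies in $\CK_v$. Moving it to the right with \eqref{eq: commutator} and \eqref{eq: symbol}, we get
$$f(tg)=(t/\bar t,x)_v^mf(g)=(t,\Nm x)_v^mf(g)=(t,\varpi)_v^{k_v(h)}f(g).$$
On the other hand, $\chi_d(t)=(t,\varpi)_v^{v(d)}$, and $(\cdot,\varpi)_v$ has exact order $n$ on $\CO_{K_v}^\times$. This proves the congruence. Since $k_v(h)\ge0$, it implies $k_v(h)\ge v(\fd(d))$. The places of $S$ contribute bounded factors to $\eta(h)$ and to $|\fd(d)|$, so the inequality follows.
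\end{proof}

\begin{lem}\label{lem: hecke}
Let $v\notin S$ be inert, and let $k\ge0$ be a multiple of $n$. There is $\zeta_k\in\mu_n$ such that $f(h'h)=\zeta_kf(h')$ for all $h\in C_k$ and all $h'\in H(\A)$ with trivial $v$-component.
\end{lem}
\begin{proof}
Fix $h_k\in C_k$. By the Iwasawa decomposition, $h_k=\zeta_k\,u\,\tilde\varpi^k\kappa$ with $\zeta_k\in\mu_n$, $u\in U(F_v)$ and $\kappa\in\CK_v$. Here $\tilde\varpi^k\in Z$. The group $T(F_v)$ normalizes $U(F_v)$, commutes with $Z$ and lies in $\CK_v$. Since $C_k=T(F_v)h_kH(\CO_v)$, every $h\in C_k$ has such a decomposition with the same $\zeta_k$. The lemma follows from the invariance properties of $f$.
\end{proof}

\subsection{The intertwining integral}
Let $w$ be any finite place of $K$, with uniformizer $\varpi$ and residue field of size $Q$. We lift $w_0$ at $w$ as $u(-1)u^-(1)u(-1)$. If $w$ does not lie over $S$, this lift belongs to $\CK_w$. From $u(x^{-1})=\tilde x^{-1}u(1)\tilde x$ we obtain
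\begin{equation}\label{eq: bruhat}
w_0u(x^{-1})=u(-x)\,\tau(x)\,u^-(x),\qquad \tau(x)=w_0\tilde x^{-1}w_0^{-1}\tilde x,\qquad x\in K_w^\times.
\end{equation}
The element $\tau(x)$ lies over $a(x^2)$ and does not depend on the lift $\tilde x$. We have $\tau(1)=1$ and $\tau(\varpi^nx)\in Z\tau(x)$.

\begin{lem}\label{lem: intertwining}
Suppose that $w$ does not lie over $S$, and give $\CO_w$ volume one. Let $\psi$ be a function on $\PP^1(\CO_w/\varpi)$, viewed as a function on $\wt G$ through the bottom row at $w$. Let $\tilde b\in\wt D(\A)$ and $\kappa\in\CK_w$, and let $g\in\wt G$ have trivial $w$-component. If $\psi$ is constant or has sum zero, then for $\Re(z)>0$
$$\int_{K_w}(f\psi)(\tilde b\,w_0u(y)\kappa g)\,\eta_w(w_0u(y))^{1+z}dy=\gamma_\psi(z)\,\psi(\kappa)f(\tilde bg),$$
where
$$\gamma_\psi(z)=\frac{1-Q^{-1-nz}}{1-Q^{-nz}}\quad\text{if $\psi$ is constant},\qquad \gamma_\psi(z)=\frac{Q^{-nz}-Q^{-1}}{1-Q^{-nz}}\quad\text{if $\psi$ has sum zero}.$$
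\end{lem}
\begin{proof}
For $y\in\CO_w$ we have $w_0u(y)\in\CK_w$. As $y$ runs through the residue field, the bottom row of $w_0u(y)\kappa$ runs through all lines except that of $\kappa$. So this range contributes
$$Q^{-1}\Big(\sum\psi-\psi(\kappa)\Big)f(\tilde bg).$$
Now let $y^{-1}=\varpi^ie$ with $i\ge1$ and $e\in\CO_w^\times$. By \eqref{eq: commutator},
$$\tau(\varpi^ie)=a(e)\tau(\varpi^i)a(e)=(e,\varpi)_w^i\,\tau(\varpi^i)a(e)^2,$$
where $a(e)$ is lifted to $\CK_w$. By \eqref{eq: bruhat}, the integrand is therefore
$$(e,\varpi)_w^i\,Q^{-i(1+z)}\,\psi(\kappa)\,f(\tilde b\,\tau(\varpi^i)g).$$
Its integral over $e$ vanishes unless $n\mid i$, and in that case $\tau(\varpi^i)\in Z$. The shell $|y|_w=Q^i$ has volume $Q^i(1-Q^{-1})$. So the range $y\notin\CO_w$ contributes
$$(1-Q^{-1})\frac{Q^{-nz}}{1-Q^{-nz}}\,\psi(\kappa)f(\tilde bg).$$
Adding the two contributions gives the result.
\end{proof}

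Suppose that $\psi$ has sum zero. Integrating first at $w$ in \eqref{eq: intertwining} and comparing the two cases of the lemma, we obtain
\begin{equation}\label{eq: steinberg}
M(z)(f\psi)=\frac{Q^{-nz}-Q^{-1}}{1-Q^{-1-nz}}\,(M(z)f)\,\psi.
\end{equation}

\section{Local theory at the remaining places}

\begin{lem}\label{lem: multiplier}
Let $f\in\CV$. There is an entire function $b(z)\not\equiv0$ such that $b(z)M(z)f$ is entire, and both functions have polynomial growth in vertical strips.
\end{lem}
\begin{proof}
The function $M(z)f$ lies in a fixed finite dimensional space, so it suffices to treat its values at finitely many points $\tilde x\kappa$. Choose $S$ as in \S4. By Lemma \ref{lem: intertwining}, the integral \eqref{eq: intertwining} is a constant multiple of $\zeta_K^S(nz)/\zeta_K^S(1+nz)$ times the corresponding integral over the places above $S$.

At a finite place $w$ above $S$, formula \eqref{eq: bruhat} shows that the factor $f$ in the integrand is invariant under $y\mapsto\varpi^{-n}y$ once $|y|_w$ is large. So integration at $w$ produces a Laurent polynomial in $Q^{-z}$ divided by $1-Q^{-nz}$.

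At a complex place, $f$ is a $\CK_w$-finite function on $\PP^1(\C)$. Its average over the argument of $y$ is a polynomial in $\eta_w(w_0u(y))=(1+y\bar y)^{-1}$. So integration at $w$ produces a rational function of $z$.

We may thus take for $b(z)$ the product of $z(nz-1)\zeta_K^S(1+nz)$ with all these denominators.
\end{proof}

\begin{prop}\label{prop: choice}
Suppose that $P_{d_0}(1)\ne0$. Let $S$ be a finite set of places such that the primes of $K$ above $S$ generate its class group. Suppose also that every $v\notin S$ is good, that $v(d_0)=0$ and that $\varphi$ is right $H(\CO_v)$-invariant there. Then there is $f\in\CV$, right $\CK_v$-invariant for $v\notin S$, such that
\begin{enumerate}
\item $f^d$ vanishes on $H(\A)$ unless $d\in d_0F_v^{\times n}$ for all $v\in S$;
\item $I(\varphi,f,z)$ is not identically zero.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct an inducing character. Let $A=\{a(x):\Nm x\in\A^{\times n}\}\subset D(\A)$, with local components $A_v$. By \eqref{eq: decomposition}, we have $\wt A=\mu_nT(\A)Z$, and this group is abelian. If $a(x^n)\in T(\A)$, then $x(\Nm x)^{-m}$ has norm one and has the same $n$-th power as $x$. So the images of $T(\A)$ and $Z$ in $D(\A)$ meet in $T(\A)^n$, where the two lifts agree. Hence there is a genuine character $\omega=\otimes\omega_v$ of $\wt A$ which is trivial on $Z$ and equals $\chi_{d_0}$ on $T(\A)$.

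If $x\in K^\times$ and $a(x)\in A$, then $\chi_{\Nm x}=1$, so $\Nm x\in F^{\times n}$ by Lemma \ref{lem: kummer}. Formula \eqref{eq: decomposition} now shows that $\omega$ is trivial on $A\cap D(F)$. It also shows that $\omega_v$ is trivial on $A_v\cap\CK_v$ for $v\notin S$.

Next we define local functions. For $v\notin S$, let $f_v$ be supported on $U(F_v)\wt A_v\CK_v$, with $f_v(u\alpha\kappa)=\omega_v(\alpha)$. For $v\in S$, choose smooth functions $\xi_v$ on $H(F_v)$, compactly supported modulo $T(F_v)$, with $\xi_v(th)=\chi_{d_0}(t)\xi_v(h)$ and
$$J=\int_{T(F_S)\bs H(F_S)}\prod_{v\in S}\xi_v(h_v)\,P_{d_0}(h)\,dh\ne0.$$
This is possible because $P_{d_0}(1)\neq0$. The set $U(F_v)A_vH(F_v)$ is open, and $U(F_v)A_v\cap H(F_v)=T(F_v)$. So, given a real number $\sigma\ge2$, we can define a smooth function $f_v$ supported over this set by
$$f_v(u\alpha h)=\omega_v(\alpha)\,\xi_v(h)\,\eta_v(h)^{-1-\sigma}.$$
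Put $f_0=\otimes_vf_v$ and
$$f(g)=\sum_{e\in F^\times/F^{\times n}}f_0(a(e)g).$$
In a nonzero term, $g$ determines $v(e)$ modulo $n$ for all $v\notin S$. So the sum is locally finite, and the number of nonzero terms is bounded in terms of $S$. By \eqref{eq: decomposition}, the elements $a(e)$ represent $D(F)/(A\cap D(F))$. Hence $f\in\CV^\infty$.

By \eqref{eq: commutator} and \eqref{eq: symbol}, we have $f_0(a(e)tg)=\chi_{d_0/e}(t)f_0(a(e)g)$ for $t\in T(\A)$. Therefore
$$f^d(g)=f_0(a(d_0/d)g).$$
For $h\in H(F_v)$, the element $a(e)h$ lies in $U(F_v)A_vH(F_v)$ if and only if $a(e)\in A_v$, that is, $e\in F_v^{\times n}$. This gives (1).

Let $\eta^S=\prod_{v\notin S}\eta_v$. On $H(\A)$ we have $f\eta^{1+\sigma}=f_1\cdot(\eta^S)^{1+\sigma}$, where $f_1$ does not depend on $\sigma$, and $\eta^S\le1$. By dominated convergence, as $\sigma\to\infty$ the integral $I(\varphi,f,\sigma)$ of Theorem \ref{thm: unfolding} tends to its part over the set $\eta^S(h)=1$.

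Suppose that $f^d(h)\ne0$ for some $h$ in this set. By (1) and Lemma \ref{lem: support}, the abelian extension $K(\sqrt[n]{d/d_0})/K$ is unramified and splits above $S$. It is thus trivial, and $d\in d_0F^{\times n}$. By \eqref{eq: toric expansion} and Lemma \ref{lem: height}(1), the limit is a positive multiple of $J$. So $I(\varphi,f,\sigma)\ne0$ for some $\sigma$, which we now fix.

It remains to make $f$ a $\wt\CK$-finite function. At an archimedean place, $f_v$ is simply a smooth function on $P(F_v)\bs G(F_v)$. Replace it by a uniformly close $\CK_v$-finite one. This changes $f$ by a uniformly small amount, so $I(\varphi,f,\sigma)$ stays nonzero. Property (1) is kept, since it is vacuous at archimedean places.
\end{proof}

\section{Nonvanishing of Kummer twists}

\subsection{A summation formula}
Let $\CP$ be the space of entire functions $\bff:\C\to\CV$ which take values in a finite dimensional subspace and decrease rapidly in vertical strips. For $\bff\in\CP$ and $y,X>0$, put
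\begin{align}
W_\bff(g,y)&=\frac1{2\pi i}\int_{\Re(z)=2}\bff(z)(g)\,y^z\,dz,\nonumber\\
\Phi_\bff(X)&=\frac1{2\pi i}\int_{\Re(z)=2}I(\varphi,\bff(z),z)X^zdz=\int_{T(F)\bs H(\A)}\varphi(h)\,\eta(h)\,W_\bff(h,X\eta(h))\,dh.\label{eq: profile}
\end{align}
Moving the contour gives $W_\bff(g,y)\ll_r y^r$ for every real $r$, uniformly in $g$. By Theorem \ref{thm: unfolding}, the function $|\varphi|\eta^3$ is integrable. So the part of the last integral over any measurable set on which $\eta\le 1/Y$ is
\begin{equation}\label{eq: tail}
O(X^rY^{2-r})\qquad\text{for every }r\ge2.
\end{equation}
The implied constant depends only on $\varphi$, $\bff$ and $r$. As $\eta$ is bounded on $H(\A)$, the part over an arbitrary measurable set is $O(X^r)$.

\begin{lem}\label{lem: poisson}
If $\bff,\bff^*\in\CP$ satisfy $M(z)\bff(z)=\bff^*(-z)$, then $\Phi_\bff(X)=\Phi_{\bff^*}(1/X)$.
\end{lem}
\begin{proof}
Replacing $\bff$ by $X^z\bff$ and $\bff^*$ by $X^{-z}\bff^*$, we may assume that $X=1$. Put
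$$\phi_\bff(g)=\eta(g)W_\bff(g,\eta(g)),\qquad\theta_\bff(g)=\sum_{\gamma\in P(F)\bs G(F)}\phi_\bff(\gamma g).$$
Then $\Phi_\bff(1)=\int_{H(F)\bs H(\A)}\varphi\,\theta_\bff$, so it suffices to prove $\theta_\bff=\theta_{\bff^*}$.

We have $\phi_\bff\ll\min(1,\eta^3)$, and $\sum_{\gamma\neq1}\eta(\gamma g)^3$ is bounded on a Siegel set. So $\theta_\bff$ is bounded. Its constant term is
$$\phi_\bff+\frac1{2\pi i}\int_{\Re(z)=2}\bff^*(-z)\,\eta^{1-z}dz=\phi_\bff+\phi_{\bff^*}.$$
By \eqref{eq: functional equation}, we also have $M(z)\bff^*(z)=\bff(-z)$, so $\theta_{\bff^*}$ has the same constant term. Thus $\theta_\bff-\theta_{\bff^*}$ is a bounded continuous function with zero constant term. Unfolding shows that it is orthogonal to $\theta_\bff$ and to $\theta_{\bff^*}$ in $L^2(G(F)\bs\wt G)$. Hence it is zero.
\end{proof}

\subsection{Two evaluations at an inert prime}
Assume the hypothesis of Theorem \ref{thm: main}. By Theorem \ref{thm: waldspurger}, we can choose $B$ and $\varphi$ with $P_{d_0}(1)\ne0$. Choose $S\supset S_0$ and $f$ as in Proposition \ref{prop: choice}, and $b(z)$ as in Lemma \ref{lem: multiplier}. Then
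$$\bff(z)=b(z)e^{z^2}f,\qquad\bff^*(z)=b(-z)e^{z^2}M(-z)f$$
satisfy the hypothesis of Lemma \ref{lem: poisson}. Write $\Phi=\Phi_\bff$ and $\Phi^*=\Phi_{\bff^*}$. By that lemma and \eqref{eq: tail},
\begin{equation}\label{eq: decay}
\Phi(X)=\Phi^*(1/X)\ll_r\min(X,1/X)^r\qquad(r\ge2).
\end{equation}
By Proposition \ref{prop: choice}(2) and Mellin inversion, there is $x_0>0$ with $\Phi(x_0)\ne0$. All these data are now fixed.

Let $\fq\notin S$ be an inert prime of norm $q$. Let $\Phi_k$ and $\Phi_k^*$ be the parts of the integrals \eqref{eq: profile} for $\Phi$ and $\Phi^*$ over the set $k_\fq(h)=k$. We write $\approx$ for equality up to $O_r(q^{-r})$ for every $r$, with constants independent of $\fq$. Since $\eta(h)\ll q^{-k_\fq(h)}$, the bound \eqref{eq: tail} gives, for each fixed integer $l\ge0$,
\begin{equation}\label{eq: truncation}
\Phi(x_0q^l)\approx\sum_{k=0}^l\Phi_k(x_0q^l),\qquad\Phi^*(1/x_0)\approx\Phi_0^*(1/x_0).
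\end{equation}

\begin{prop}\label{prop: first}
We have $\Phi_0(x_0q^{2n})\approx(q^{-1}+q^{-2})\,\Phi(x_0)$.
\end{prop}
\begin{proof}
The residue field of $K$ at $\fq$ has $Q=q^2$ elements. Of the $q^2+1$ points of its projective line, $q+1$ are isotropic. Let $\psi_0$ be the characteristic function of the other points. On $H(\A)$, it is the characteristic function of the set $k_\fq(h)=0$. Put
$$\beta=\frac{q^2-q}{q^2+1},\qquad\psi=\psi_0-\beta,\qquad\Psi=\Phi_0-\beta\Phi,\qquad\Psi^*=\Phi_0^*-\beta\Phi^*.$$
Then $\psi$ has sum zero, $\Psi=\Phi_{\bff\psi}$ and $\Psi^*=\Phi_{\bff^*\psi}$. By \eqref{eq: steinberg}, Lemma \ref{lem: poisson} applies to the pair
$$(1-q^{-2-2nz})\,\bff(z)\psi,\qquad(q^{2nz}-q^{-2})\,\bff^*(z)\psi.$$
At $X=x_0q^{2n}$, it gives
$$\Psi(x_0q^{2n})-q^{-2}\Psi(x_0)=\Psi^*(1/x_0)-q^{-2}\Psi^*(q^{-2n}/x_0).$$
We have $\Psi^*(q^{-2n}/x_0)\approx0$ by \eqref{eq: tail}. By \eqref{eq: decay} and \eqref{eq: truncation},
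$$\Psi(x_0q^{2n})\approx\Phi_0(x_0q^{2n}),\qquad\Psi(x_0)\approx\Psi^*(1/x_0)\approx(1-\beta)\Phi(x_0).$$
Since $(1+q^{-2})(1-\beta)=q^{-1}+q^{-2}$, the proposition follows.
\end{proof}

\begin{prop}\label{prop: second}
For $k=n,2n$, we have $\Phi_k(X)=c_k\Phi_0(Xq^{-k})$, where $c_k$ is independent of $X$ and $c_k=O(q^{-k/4})$.
\end{prop}
\begin{proof}
We have $W_\bff(h,y)=f(h)W(y)$ for a scalar function $W$. Let $H^\fq$ be the group of elements of $H(\A)$ with trivial $\fq$-component. As $T(F_\fq)$ is compact, $T(F)$ projects to a discrete subgroup of $H^\fq$. Let $\Omega$ be a fundamental domain for it. Then $\Omega\times C_k$ is a fundamental domain for $T(F)$ in the set $k_\fq(h)=k$. By Lemma \ref{lem: hecke},
$$\Phi_k(X)=\zeta_kq^{-k}\int_\Omega f(h')\,\eta(h')\,W(Xq^{-k}\eta(h'))\int_{C_k}\varphi(h'h)\,dh\,dh'.$$
By Lemma \ref{lem: height}(2), the inner integral is a Hecke operator. It equals $\lambda_k\varphi(h')$, where
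$$\lambda_k=q^{k/2}(s_k-q^{-1}s_{k-2}),\qquad s_k=\alpha^k+\alpha^{k-2}+\dots+\alpha^{-k},$$
and $\alpha^{\pm1}$ are the Satake parameters of $\pi_\fq$. So $c_k=\zeta_kq^{-k}\lambda_k$. The estimate follows from the bound $q^{-1/4}\le|\alpha|\le q^{1/4}$ of Gelbart and Jacquet \cite{GJ}.
\end{proof}

\subsection{Proofs of the main results}\label{sec: proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that, for the prime $\fq$, no $d$ satisfies (1), (2) and (3). We show that $q$ is bounded.

Let $0<k<2n$ with $k\ne n$. In $\Phi_k(X)$, integrate first over $[T]$. The inner integral is \eqref{eq: toric expansion}. If it is nonzero at $h$, then $f^d(h)P_d(h)\ne0$ for some $d$. This $d$ satisfies (1), by Theorem \ref{thm: waldspurger} applied to a translate of $\varphi$. It satisfies (2) by Proposition \ref{prop: choice}. By Lemma \ref{lem: support}, the prime $\fq$ divides $\fd(d)$, and $|\fd(d)|\le C/\eta(h)$. Since (3) fails, we get $\eta(h)<Cq^{-2n-\epsilon}$. So $\Phi_k(X)$ equals its part over this range, and \eqref{eq: tail} gives
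$$\Phi_k(X)\approx0\qquad(X\le x_0q^{2n}).$$

Now apply \eqref{eq: truncation} with $l=0,n,2n$. Using \eqref{eq: decay} and Proposition \ref{prop: second}, we find
\begin{align*}
\Phi(x_0)&\approx\Phi_0(x_0),\\
0&\approx\Phi_0(x_0q^n)+c_n\Phi_0(x_0),\\
0&\approx\Phi_0(x_0q^{2n})+c_n\Phi_0(x_0q^n)+c_{2n}\Phi_0(x_0).
\end{align*}
Hence $\Phi_0(x_0q^{2n})\approx(c_n^2-c_{2n})\Phi(x_0)$. Comparing with Proposition \ref{prop: first} and dividing by $\Phi(x_0)$, we obtain
\begin{equation}\label{eq: contradiction}
q^{-1}+q^{-2}\approx c_n^2-c_{2n}=O(q^{-n/2}).
\end{equation}
As $n\ge3$, this bounds $q$.

For the last assertion, put $Y=X^{1/(2n+\epsilon)}$. There are $\gg Y/\log Y$ inert primes with norm between $Y/2$ and $Y$. For large $X$, each of them divides $\fd(d)$ for some $d$ with $|\fd(d)|\le X$ which satisfies (1) and (2). A single such $\fd(d)$ is divisible by $O(1)$ of these primes.
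\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: cubic}]
We have $L(s,\pi\times\rho_d)=L(s,\pi_K\otimes\chi_d)$. Each class in $\Q^\times/\Q^{\times3}$ contains a unique positive cube-free integer, namely $|\fd(d)|$. So (1) is a special case of Theorem \ref{thm: main}.

For (2), apply (1) to the representation attached to $\mathcal E$ by the modularity theorem. Let $d>1$ be cube-free. The difference of the two ranks is the dimension of the $\chi_d$-eigenspace of $\mathcal E(K(\sqrt[3]d))\otimes\C$. Nekov\'a\v r \cite[Theorem A$'$]{Ne}, extending work of Bertolini and Darmon, proved the following. If $\chi$ is a ring class character of $K$ with $L(\mathcal E/K,\chi,1)\ne0$, and $\mathcal E$ has no complex multiplication by an imaginary quadratic subfield of the field cut out by $\chi$, then the $\chi$-eigenspace is zero. The only quadratic subfield of $K(\sqrt[3]d)$ is $K=\Q(\sqrt{-3})$, so this applies to $\chi_d$.
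\end{proof}

\begin{rmk}
The calculation can be checked by running it without a cover, that is, with $n=1$. Then no ramified periods occur, so \eqref{eq: contradiction} must be true. Indeed, with $\lambda=\alpha+\alpha^{-1}$ one has $c_1=q^{-1/2}\lambda$ and $c_2=q^{-1}(\lambda^2-1)-q^{-2}$, so that $c_1^2-c_2=q^{-1}+q^{-2}$ exactly. On the cover, the summation formula still demands a term of size $q^{-1}$. The Hecke operators of degrees $q^n$ and $q^{2n}$ are too small to supply it, and the new Kummer twists make up the difference.
\end{rmk}

\begin{thebibliography}{BBCFH}

\bibitem[BK]{BK} A. Braverman and D. Kazhdan, \emph{On the Schwartz space of the basic affine space}, Selecta Math. (N.S.) \textbf{5} (1999), 1--28.

\bibitem[BBCFH]{BBCFH} B. Brubaker, A. Bucur, G. Chinta, S. Frechette and J. Hoffstein, \emph{Nonvanishing twists of $\GL(2)$ automorphic $L$-functions}, Int. Math. Res. Not. (2004), no. 78, 4211--4239.

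\bibitem[BFH]{BFH} B. Brubaker, S. Friedberg and J. Hoffstein, \emph{Cubic twists of $\GL(2)$ automorphic $L$-functions}, Invent. Math. \textbf{160} (2005), 31--58.

\bibitem[Do]{Do} T. Dokchitser, \emph{Ranks of elliptic curves in cubic extensions}, Acta Arith. \textbf{126} (2007), 357--360.

\bibitem[DD]{DD} T. Dokchitser and V. Dokchitser, \emph{Computations in non-commutative Iwasawa theory}, with an appendix by J. Coates and R. Sujatha, Proc. London Math. Soc. (3) \textbf{94} (2007), 211--272.

\bibitem[FKK]{FKK} J. Fearnley, H. Kisilevsky and M. Kuwata, \emph{Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J. London Math. Soc. (2) \textbf{86} (2012), 539--557.

\bibitem[FH]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. (2) \textbf{142} (1995), 385--423.

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.

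\bibitem[JL]{JL} H. Jacquet and K. F. Lai, \emph{A relative trace formula}, Compositio Math. \textbf{54} (1985), 243--310.

\bibitem[KP]{KP} D. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES \textbf{59} (1984), 35--142.

\bibitem[KN]{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem[Ma]{Ma} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 1--62.

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics 113, Cambridge University Press, 1995.

\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012), 588--668.

\bibitem[Sa]{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\GL(2)$}, Compositio Math. \textbf{85} (1993), 99--108.

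\bibitem[Tu]{Tu} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\GL(2)$}, Amer. J. Math. \textbf{105} (1983), 1277--1307.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

\end{thebibliography}

\end{document}
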